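\documentclass[onecolumn,amsmath,amssymb]{revtex4-2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\begin{document}

\title{Universal Parametric Spectral Correlations in Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the joint local level statistics of $H,H+V_1,\dots,H+V_p$,
where $H$ is a real symmetric or complex Hermitian Wigner matrix and the $V_a$
are deterministic perturbations of arbitrary rank, which need not commute or be
small. At every energy in the bulk, the limit is proved to depend only on the
symmetry class and on traces of products of the associated scattering matrices.
In the unitary class, all correlation functions of a pair of spectra are
explicit determinants. Both the Gaussian-ensemble formula of Smolyarenko,
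Marchetti and Simons and the parametric universality of Simons and Altshuler
thereby become theorems for matrices with independent non-Gaussian entries.
\end{abstract}

\maketitle

Random matrices entered physics as models of nuclear levels, on the premise that
correlations at the scale of the level spacing are insensitive to the details of
the Hamiltonian~\cite{mehta}. For Wigner matrices, whose entries are independent
but otherwise arbitrary, this premise is now a theorem. Near any energy in the
bulk, the unfolded levels converge to the sine process of the Gaussian
orthogonal ($\beta=1$) or unitary ($\beta=2$) ensemble, GOE or
GUE~\cite{fixed}. Loop equations have recently given another route to such
statements~\cite{bh}.

A stronger universality is expected when the spectrum of $H$ is compared with
that of $H+V$. Simons and Altshuler~\cite{sa} argued that an extended
perturbation enters the cross-correlations through a single scale. Local
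perturbations behave differently, as the rank-one solution of Aleiner and
Matveev~\cite{am} shows. Smolyarenko, Marchetti and Simons~\cite{sms} unified the
two cases by a determinantal formula for all correlation functions of $H$ and
$H+V$, with $H$ in the GUE and energies near the band center. The formula was
then extended to unitarily invariant ensembles~\cite{ss}, and a $\sigma$-model
calculation expressed the two-point function of disordered conductors, for
$\beta=1,2$, through the scattering phases of $V$~\cite{mss}. These derivations
are at a physical level of rigor. They rest on invariance of the ensemble,
on replacing eigenvector components by Gaussian variables, or on a saddle point.

For Wigner matrices, the rigorous results we know of treat neighboring
questions. Huang~\cite{huang} proved that the levels of successive minors
converge to the bead process~\cite{bead}; see also Ref.~\cite{himwich}, and
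Ref.~\cite{minor} for the spectral edge. This corresponds to infinitely strong
potentials on finitely many sites. Cipolloni, Erd\H os and
Schr\"oder~\cite{quenched} proved that level spacings decouple when the
perturbation is well above the scale at which correlations survive. Results on
Gaussian eigenvector overlaps~\cite{by,ces,overlaps} describe the response to first
order in $V$. None of these gives the joint statistics for a general perturbation
that moves the levels by an amount comparable to their spacing.

The purpose of this Letter is to solve that problem, in both symmetry classes and
for any number of perturbations at once. Let $H=H^\dagger$ be an $N\times N$ real
($\beta=1$) or complex ($\beta=2$) matrix whose entries on and above the diagonal
are independent and centered. The variables $\sqrt N H_{jk}$ have one fixed law
for $j<k$ and another for $j=k$, with all moments finite, and
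$\EE|H_{jk}|^2=1/N$, $\EE H_{jj}^2=2/\beta N$. For $\beta=2$ we also require
$\EE H_{jk}^2=0$ when $j<k$. Write $\rho_{\rm sc}$ for the semicircle density on
$[-2,2]$ and $m_{\rm sc}$ for its Stieltjes transform. Fix $E\in(-2,2)$ and put
$\rho=\rho_{\rm sc}(E)$ and $m=m_{\rm sc}(E+\ii0)=-E/2+\ii\pi\rho$.

Let $V_0=0$, and let $V_1,\dots,V_p$ be deterministic, $N$-dependent Hermitian
matrices, real if $\beta=1$. The unfolded density of states of $H+V_a$ is the
point measure $\nu_a$ with atoms at $N\rho(\lambda-E)$, where $\lambda$ runs over
the eigenvalues of $H+V_a$. To each perturbation we attach a unitary scattering
matrix $S_a$ and an amplitude $A_a$,
\begin{equation}\label{SA}
S_a=\frac{1+\bar mV_a}{1+mV_a},\qquad
A_a=\frac{1-S_a}{2\pi\ii}=\frac{\rho V_a}{1+mV_a}.
\end{equation}
Our only assumption on the perturbations is the existence of the finite limits
\begin{equation}\label{tau}
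\tau=\Big\{\lim_{N\to\infty}\tr B_1\cdots B_k\ :\ k\ge1,\
B_i\in\{A_1,A_1^\dagger,\dots,A_p,A_p^\dagger\}\Big\}.
\end{equation}
Unitarity gives $\pi\tr A_a^\dagger A_a=-\im\tr A_a$, so these limits exist along
a subsequence whenever each $\tr A_a$ is bounded. In terms of the eigenvalues $v$
of $V_a$, boundedness means that $\sum v^2/(1+v^2)$ and $\sum v/(1+v^2)$ are
$O(1)$. No further restriction is placed on the rank, norm or eigenvectors of
$V_a$. We prove two statements.

(A) \emph{Under assumption (\ref{tau}), $(\nu_0,\dots,\nu_p)$ converges in law,
in the vague topology, and all its correlation functions converge weakly. The
limit depends only on $\beta$ and $\tau$.}

(B) \emph{Let $\beta=2$ and $p=1$, and suppose that
$\sigma^2=\lim\pi^2\tr A_1^\dagger A_1$ is positive. The limiting correlation
function of $k$ distinct levels of $H$ and $l$ distinct levels of $H+V_1$ is}
\begin{equation}\label{det}
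R_{kl}(\{x_i\},\{x'_j\})=\det\begin{pmatrix}
K(x_i-x_{i'})&K_-(x_i-x'_{j'})\\ K_+(x'_j-x_{i'})&K(x'_j-x'_{j'})
\end{pmatrix},
\end{equation}
\emph{where $K(x)=\sin(\pi x)/\pi x$ and}
\begin{gather}
K_+(x)=\frac12\int_{-1}^1\mathcal D(u)\,e^{\ii\pi ux}du,\qquad
K_-(x)=-\frac12\int_{|u|>1}\frac{e^{\ii\pi ux}}{\mathcal D(u)}\,du,
\label{kernel}\\
\mathcal D(u)=\lim_{N\to\infty}\det\Big(\frac{1-u}2+\frac{1+u}2\,S_1\Big).
\label{D}
\end{gather}
The second integral is an $L^2$ Fourier transform. If $\sigma=0$, then $\tau$ is
that of a scalar perturbation, and by (A) the two limiting spectra are
translates of each other.

For both values of $\beta$ the limit in (A) has an explicit construction. Let
$\{x_j\}$ be the sine process of unit density. Independently, let
$\Theta^a_{jk}$ be the joint limit in law of $\chi_j^\dagger A_a\chi_k$, where
the $\chi_j$ are independent standard real or complex Gaussian vectors. For
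$\im w>0$ and $y>0$, set
\begin{equation}\label{dy}
d^y_j(w)=\mathbf 1_{|x_j|\le y^2}\Big(\frac1{x_j-w}-\frac1{x_j-\ii y}\Big).
\end{equation}
Then the limit of $\nu_a$ is the representing measure of the Herglotz function
\begin{equation}\label{limit}
\ii\pi+\lim_{y\to\infty}\Big\{\sum_jd^y_j(w)
-\partial_w\log\det\nolimits_{jk}\big[\delta_{jk}+\Theta^a_{jk}d^y_k(w)\big]\Big\},
\end{equation}
the limit being taken in law, jointly in $a$, with $\Theta^0=0$.

Two special cases connect these statements with earlier work. First, if $V_1$ has
fixed nonzero eigenvalues $v_1,\dots,v_r$, then
\[
\mathcal D(u)\propto\prod_{k=1}^r\big(1-Ev_k/2-\ii\pi\rho v_ku\big).
\]
A constant factor in $\mathcal D$ cancels from (\ref{det}). At $E=0$ this is the
Fourier symbol of the differential operator of Ref.~\cite{sms}, and for general
$E$ it agrees with the reactance-matrix parametrization of Refs.~\cite{ss,mss}.
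The form of the kernel is thus due to those authors. What is new is that it holds
without any invariance: a potential on a single site and a projector on a
delocalized vector give the same statistics, whatever the law of the entries. The
result includes resonant scatterers, with $Ev_k=2$, and diverging $v_k$.

Second, take $V_a=\alpha_aV$ with $\tr V=0$, $\|V\|\to0$ and
$\rho^2\tr V^2\to1$. Then $\tr A_a\to\alpha_a^2(E/2\rho-\ii\pi)$, the traces of
two factors tend to $\alpha_a\alpha_b$, and all longer traces vanish. The real
part of $\tr A_a$ merely translates $\nu_a$. Once this drift is removed, the
joint law of the spectra at any finite set of parameter values depends on $\beta$
and the $\alpha_a$ alone, which is the universality proposed in Ref.~\cite{sa}.
For a pair, $\mathcal D(u)\propto e^{\pi^2\alpha_1^2u^2/2}$. Statement (A) also
covers mixtures of local and extended perturbations, and noncommuting families.

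We now give the proofs. After adding a small Gaussian component to $H$, we show
that the eigenvectors in a window of about $N^{1/100}$ levels can be rotated at
random with almost no change in the law of the matrix. The levels outside the
window replace $V_a$ by $A_a$. What remains is a determinant involving one Haar
matrix, which we control by a second-moment bound that is uniform in its size.

We write $\xi\prec\xi'$ if, for all $\epsilon,D>0$ and large $N$, the inequality
$|\xi|\le N^\epsilon\xi'$ holds with probability at least $1-N^{-D}$. A quantity
is \emph{negligible} if it is $\prec N^{-c}$ for some $c>0$. Let $\|B\|_2$ be the
Hilbert--Schmidt norm and $\|B\|_\circ=\|B\|_2+|\tr B|$. A deterministic matrix
is \emph{admissible} if $\|B\|_\circ=O(1)$. The $A_a$ are admissible, and so are
products and adjoints of admissible matrices.

Four known results on a Wigner matrix $H$ are used. Here $(\lambda_j,\psi_j)$ are
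its eigenpairs and $G(\zeta)=(H-\zeta)^{-1}$, and the constants in (i)--(iii)
depend on the law of the entries only through bounds on their moments.
\begin{itemize}
\item[(i)] Rigidity~\cite{rigid}: $\|H\|\le3$ with probability $1-O(N^{-D})$, and
$\sup_x|\#\{\lambda_j\le x\}-N\int_{-\infty}^x\rho_{\rm sc}|\prec1$.
\item[(ii)] Eigenstate thermalization~\cite{ceh}:
$\max_{j,k}|\psi_j^\dagger B\psi_k|\prec\|B\|_\circ/N$ for deterministic $B$.
\item[(iii)] The rank-uniform local law (Theorem 2.2 of Ref.~\cite{ces}): for
deterministic traceless $B_i$, $|\re\zeta_i|\le2-c$ and
$N^{-1+c}\le\eta\le|\im\zeta_i|\le1$,
\[
\Big|\tr\prod_{i=1}^kG(\zeta_i)B_i-\prod_{i=1}^km_{\rm sc}(\zeta_i)\,
\tr\prod_{i=1}^kB_i\Big|\prec(N\eta)^{-1/2}\prod_{i=1}^k\|B_i\|_2 .
\]
\item[(iv)] Fixed-energy universality~\cite{fixed}: $\nu_0$ converges in law to
the sine process of class $\beta$.
\end{itemize}

The first step is to extend (iii) to more general functions of $H$. Put
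$\|f\|_N=N^{-1}\sum_j|f(\lambda_j)|$ and $[f]=\int f\rho_{\rm sc}$. By (ii), for
admissible $B_i$ and simultaneously for all functions $f_i$,
\begin{equation}\label{crude}
\Big|\tr\prod_{i=1}^kf_i(H)B_i\Big|\prec\prod_{i=1}^k\|f_i\|_N .
\end{equation}
Call a deterministic function \emph{slow} if
$f(\lambda)=b+\int(\lambda-\zeta)^{-1}\mu(d\zeta)+r(\lambda)$, where $b=O(1)$,
the complex measure $\mu$ has total variation $O(\log N)$ and is supported in a
domain allowed in (iii), and $\|r\|_N+[|r|]$ is negligible. For slow $f_i$ and
admissible $B_i$,
\begin{equation}\label{mean}
\tr\prod_{i=1}^kf_i(H)B_i=\prod_{i=1}^k[f_i]\;\tr\prod_{i=1}^kB_i
+\text{negligible}.
\end{equation}
Indeed, both sides are multilinear in the $f_i$. Terms containing a remainder $r$
are negligible by (\ref{crude}), because $\|(\lambda-\zeta)^{-1}\|_N\prec1$ by
(i). A constant $b$ merges two neighboring $B_i$ into one admissible matrix. We
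may thus assume that every $f_i$ is a resolvent, and split off the scalar part
$N^{-1}\tr B_i$ of each $B_i$. For $k=1$ its contribution is evaluated by (i).
For $k\ge2$ it fuses two resolvents into a multiple of
$N^{-1}G(\zeta)G(\zeta')$, which is negligible in (\ref{crude}), and it changes
$\tr\prod B_i$ by $O(1/N)$. The traceless parts are covered by (iii).

Set $\ell=N^{-0.99}$, $I=[E-\ell,E+\ell]$ and $z=E+w/N\rho$, with $w$ in a
compact subset of the upper half-plane. We shall need the functions
\begin{equation}\label{fz}
\pi_I=\frac{\mathbf 1_I}{2\ell\rho},\qquad
f_z(\lambda)=\frac{1-\mathbf 1_I(\lambda)}{\lambda-z}
+\frac{\ii\pi}{2\ell}\mathbf 1_I(\lambda)-m .
\end{equation}
Any function $g$ with $|g|\le C\ell/((\lambda-E)^2+\ell^2)$ and total variation
$O(1/\ell)$ is slow. To see this, truncate it to $|\lambda-E|\le c$, at a cost
$O(\ell)$, and convolve it with the Poisson kernel of width $\eta=N^{-0.995}$.
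The error of the convolution is at most
$C\int\eta(\eta+|\lambda-x|)^{-1}|dg(x)|$, whose norm $\|\cdot\|_N$ and
semicircle average are $\prec\eta/\ell$. This applies to $\pi_I$ and to
$f_z+m-(\lambda-E-\ii\ell)^{-1}$, so both functions in (\ref{fz}) are slow.
Moreover $[\pi_I]-1$ and $[f_z]$ are negligible, the latter because $\re m$ is
the principal value of $\int\rho_{\rm sc}/(\lambda-E)$. Since
$\sup_w\|f_z-f_E\|_N\prec1/N\ell$, all estimates involving $f_z$ are uniform
in $w$.

The second step is a resummation of the Born series. Let $f$ be slow, with $[f]$
negligible and $|f|\le C/(|\lambda-E|+N^{-1+c})$ on $[-3,3]$; the function $f_z$
is an example. On that interval $|f|$ is bounded by a multiple of the positive
slow function $\int_{N^{-1+c}}^1((\lambda-E)^2+\eta^2)^{-1}d\eta$. Factor
$F=f(H)/\rho$ as $F_1F_2$, where $F_1,F_2$ are functions of $H$ of modulus
$|F|^{1/2}$, and put $Y=F_2AF_1$ with $A=A_a$. If $h_1,h_2\ge0$ are slow,
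(\ref{mean}) shows that
\begin{equation}\label{small}
\|h_1^{1/2}AFAh_2^{1/2}\|_2^2=\tr h_1AFAh_2A^\dagger F^\dagger A^\dagger
\quad\text{is negligible}.
\end{equation}
Hence $\|Y^2\|_2$ is negligible. So are $\tr Y$ and $\tr Y^2$ by (\ref{mean}),
whereas $\|Y\|_2\prec1$ by (\ref{crude}). The series for $\log\det(1+Y)$ and for
$(1+Y)^{-1}=(1-Y)(1-Y^2)^{-1}$ therefore converge, and give
\begin{equation}\label{born}
\det(1+AF)=1+\text{negligible},\qquad
(1+AF)^{-1}=1-AF_1(1+Y)^{-1}F_2,\qquad\|(1+Y)^{-1}\|\prec1 .
\end{equation}

One consequence is a bound on the perturbed resolvent
$G_V(\zeta)=(H+V-\zeta)^{-1}$, valid whenever the amplitude $A$ of $V$ is
admissible. For deterministic unit vectors $e,e'$,
\begin{equation}\label{iso}
|e^\dagger G_V(\zeta)e'|\prec1\qquad\text{if}\quad
|\re\zeta-E|\le C/N,\quad c/N\le\im\zeta\le C\ell .
\end{equation}
To prove it, let $\zeta'=\zeta+\ii N^{-1+\epsilon}$ and
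$f=(\lambda-\zeta')^{-1}-m$. With $G=G(\zeta')$ we have
$1+VG=(1+mV)(1+AF)$, and so, for the bounded deterministic vector
$e''=(1+mV)^{-1}e'$,
\[
e^\dagger G_V(\zeta')e'=e^\dagger Ge''-e^\dagger GAF_1(1+Y)^{-1}F_2e'' .
\]
Each of $\||G|^{1/2}e\|$, $\||G|^{1/2}e''\|$, $\|F_2e''\|$ and
$\||G|^{1/2}AF_1\|_2$ is $\prec1$ by (\ref{crude}). This proves the bound at
$\zeta'$. It passes to $\zeta$ because
$|(\lambda-\zeta)^{-1}-(\lambda-\zeta')^{-1}|\le
CN^\epsilon\im(\lambda-\zeta')^{-1}$ and $\epsilon$ is arbitrary.

The third step consists of three integrations by parts. Put
$\nabla_{jk}=\partial_{kj}+(2/\beta-1)\partial_{jk}$, where $\partial_{jk}$
differentiates with respect to the $(j,k)$ entry. Taylor's formula gives
\begin{equation}\label{stein}
\EE H_{jk}\Psi=N^{-1}\EE\nabla_{jk}\Psi+O(N^{-3/2+\epsilon}\Lambda)
\end{equation}
if the second derivatives of $\Psi$ in this entry are $\prec\Lambda$, uniformly
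as the entry is scaled down to zero. There is no error for Gaussian entries.
Below, the uniformity follows from (\ref{iso}) by a resolvent expansion, since
$H_{jk}\prec N^{-1/2}$. Exceptional events do not contribute, because the
resolvents are deterministically $O(N)$.

We begin with a bound free of factors $N^\epsilon$, following the loop-equation
argument of Ref.~\cite{bmp}. Suppose in addition that $\|V\|_2=O(1)$, and let
$g=N^{-1}\tr G_V(\zeta)$ at $\zeta=E+\ii\eta$. By (\ref{iso}),
$\tr VG_V\prec\sqrt N$. The quantity $q=1+\zeta g+g^2$ therefore differs from
$N^{-1}\tr HG_V+g^2$ by a term $\prec N^{-1/2}$. Apply (\ref{stein}) with
$\Psi=(G_V)_{kj}\,q^{r-1}\bar q^{\,r}$ and $\Lambda=1$. The term $g^2$ cancels,
and the identity $\|G_V\|_2^2=N\im g/\eta$ bounds the remaining terms:
\[
\EE|q|^{2r}\le C_r\,\EE\big(|q|^{2r-1}\varepsilon+|q|^{2r-2}\varepsilon^2\big)
+N^{-1/3},\qquad\varepsilon=(1+|g|)/N\eta .
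\]
Young's inequality gives $\EE|q|^{2r}\le C_r\EE\varepsilon^{2r}+2N^{-1/3}$. Now
$q=(g-m_{\rm sc})(g-1/m_{\rm sc})$, and the second factor has imaginary part at
least $c$. For large $N\eta$ the term $|g|$ in $\varepsilon$ can thus be absorbed
on the left. In terms of $s_a(w)=\int\nu_a(dx)/(x-w)$ and $\kappa=2N\rho\ell$, we
obtain, when $\|V_a\|_2=O(1)$,
\begin{equation}\label{micro}
\EE|s_a(\ii y)-m/\rho|^{2r}\le C_r(y^{-2r}+N^{-1/3}),\qquad C_r\le y\le\kappa .
\end{equation}
In particular $\EE\,\nu_a([-y,y])^{2r}\le C_r'y^{2r}$ for $1\le y\le\kappa$. The
last bound holds for every $V_a$ satisfying (\ref{tau}): only $O(1)$ eigenvalues
of $V_a$ exceed $1$ in modulus, and removing them changes level counts by $O(1)$.
It therefore suffices to prove convergence in law in (A).

Next, let $W$ be an independent GOE or GUE matrix, and set
\[
X=\sqrt{1-t}\,H+\sqrt t\,W,\qquad W^\perp=\sqrt{1-t}\,W-\sqrt t\,H .
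\]
Both are Wigner matrices with uniformly bounded moments. When (\ref{stein}) is
applied to $H$ and to $W$, the derivatives with respect to $X$ cancel, leaving
\begin{equation}\label{perp}
\EE W^\perp_{jk}\Psi(X,W^\perp)=N^{-1}\EE\nabla^\perp_{jk}\Psi
+O(\sqrt t\,N^{-3/2+\epsilon}\Lambda),
\end{equation}
where $\nabla^\perp$ acts on $W^\perp$. Let $\Phi(X)$ be a smooth function, with
bounded derivatives, of finitely many values $s_a(w)$ computed from $X$. Its
first three derivatives in any entry are $\prec1$ by (\ref{iso}). Since
$dX/dt=W^\perp/(2\sqrt{t(1-t)})$, Eq.~(\ref{perp}) gives
$|d\,\EE\Phi/dt|\le N^{1/2+\epsilon}$, as in the continuity argument of
Ref.~\cite{by}. From now on $t=N^{-3/4}$, so that
$\EE\Phi(X)-\EE\Phi(H)\to0$. Herglotz functions that are bounded at one point
form a normal family, and their convergence implies vague convergence of their
measures. Hence (iv) holds for $X$, and it is enough to prove that the functions
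$s_a$ computed from $X$ converge jointly in law. All spectral quantities below
refer to $X$.

The last integration by parts yields the rotation invariance. Let the columns of
the $N\times n$ matrix $U$ be the eigenvectors of $X$ with eigenvalues in $I$,
and let $P=UU^\dagger$. By (i), $n-\kappa\prec1$. Draw an independent Haar matrix
$O$ from ${\rm O}(n)$ or ${\rm U}(n)$, and let $X'$ be the matrix obtained from
$X$ by replacing $U$ with $UO$. We claim that
\begin{equation}\label{tv}
\text{the laws of $X$ and $X'$ differ by $o(1)$ in total variation}
\end{equation}
(see~\cite{related} for related ideas). With $\Gamma=\im G(E+\ii\ell)$ we have
$P\le2\ell\Gamma$. Apply (\ref{perp}) to $\Psi=(\Gamma W^\perp\Gamma)_{kj}$. The
leading terms sum to at most $2N^{-1}(\tr\Gamma)^2\prec N$. A second derivative
of $\Psi$ is a sum of products of resolvent entries and at most one entry of a
product of the type $GW^\perp G$. The latter is $\prec1/\ell$, because
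$\|W^\perp\|\prec1$ and $\sum_k|G_{jk}|^2=\im G_{jj}/\ell$. Thus
\begin{equation}\label{PWP}
\EE\|PW^\perp P\|_2^2\le4\ell^2\,\EE\tr(W^\perp\Gamma)^2
\le N^\epsilon\big(N\ell^2+\ell\sqrt{Nt}\big)\le2N^{-0.865+\epsilon}.
\end{equation}
Given $H$, the matrix $X$ has a density proportional to
$\exp[-(\beta N/4t)\tr(X-\sqrt{1-t}\,H)^2]$. The move $X\to X'$ is reversible for
Lebesgue measure, under which the eigenvectors are Haar distributed and
independent of the eigenvalues. The distance in (\ref{tv}) is therefore at most
$\EE\min(1,|\xi|)$, where $\xi$ is the logarithm of the ratio of the densities at
$X'$ and $X$. Put $\Delta=X'-X=P\Delta P$. Then
$\tr X\Delta=-\|\Delta\|_2^2/2$ and $H=\sqrt{1-t}\,X-\sqrt t\,W^\perp$, so
\[
|\xi|=\frac{\beta N\sqrt{1-t}}{2t}\,|\tr H\Delta|
\le\frac Nt\|\Delta\|_2^2+\frac N{\sqrt t}\|\Delta\|_2\,\|PW^\perp P\|_2 .
\]
As $\|\Delta\|_2\le2\ell\sqrt n\prec N^{-0.985}$, the two terms are
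$O(N^{-0.21})$ and $O(N^{-0.04})$ in probability. This proves (\ref{tv}), and we
may work with $X'$.

The fourth step is the bound on Haar determinants. For a complex $n\times n$
matrix $T$ and a complex diagonal matrix $d$, define
\[
\mathcal Z(T,d)=\det(1+nTOdO^\dagger),\qquad
|d|_*=\Big(\sum_j|d_j|^{3/2}\Big)^{2/3}+\Big|\sum_jd_j\Big| .
\]
We show that, on the set where $\|T\|_\circ,|d|_*\le L$, and with constants
independent of $n$,
\begin{equation}\label{lip}
\EE|\mathcal Z|^2\le C_L,\qquad
\big(\EE|\mathcal Z(T,d)-\mathcal Z(T',d')|^2\big)^{1/2}
\le C_L\big(\|T-T'\|_\circ+|d-d'|_*\big).
\end{equation}
Since $\mathcal Z$ is a polynomial in $(T,d)$, the second inequality follows from
the first, on a larger ball, by Cauchy's estimate.

Consider first the Gaussian analogue
$\mathcal Z_{\rm G}=\mathcal F(\sum_jd_j\chi_j\chi_j^\dagger)$, where
$\mathcal F(M)=\det(1+TM)$ and the $\chi_j$ are independent standard Gaussian
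$n$-vectors. Let $\partial_M$ denote the derivative in the direction $M$. As
$\mathcal F$ is affine in rank-one directions,
$\mathcal Z_{\rm G}=\prod_j(1+d_j\partial_{\chi_j\chi_j^\dagger})\mathcal F(0)$,
a device familiar from Ref.~\cite{mssp}. Writing
$\Xi_j=\chi_j\chi_j^\dagger-1$, we get
\begin{equation}\label{hoeff}
\mathcal Z_{\rm G}=\sum_{J\subset\{1,\dots,n\}}\ \prod_{j\in J}d_j\
\sum_{l\ge0}e_l(d_{J^c})\,g_J^{(l)}(0),\qquad
g_J(\xi)=\Big(\prod_{j\in J}\partial_{\Xi_j}\mathcal F\Big)(\xi\cdot1),
\end{equation}
where $e_l$ is the elementary symmetric polynomial. Terms with different $J$ are
orthogonal, because the $\Xi_j$ are independent and centered.

Let $k=|J|$. Since $\EE|\tr\Xi_jM|^2\le2\|M\|_2^2$, the mean of $|g_J(\xi)|^2$ is
at most $2^k$ times the sum of the squared moduli of all $k$th partial
derivatives of $\mathcal F$ at $\xi\cdot1$. These derivatives are
$\det(1+\xi T)$ times the $k\times k$ minors of $T_\xi=(1+\xi T)^{-1}T$. Use
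$e_k(T_\xi T_\xi^\dagger)\le k^{-k}\det(1+kT_\xi T_\xi^\dagger)$, where $e_k$ is
evaluated on the eigenvalues, and $\det M\le e^{\tr(M-1)}$ for $M\ge0$. With $C$
depending on $L$, this gives
\[
\EE|g_J(\xi)|^2\le2^kk!^2k^{-k}
\det\big[(1+\xi T)(1+\xi T)^\dagger+kTT^\dagger\big]
\le C^{k+1}k!\,e^{C|\xi|^2}.
\]
Cauchy's estimate on $|\xi|=\sqrt l$ yields
$\EE|g_J^{(l)}(0)|^2\le C^{k+l+1}k!\,l!$. Next we use
$|1+x|\le\exp(\re x+C|x|^{3/2})$, together with
$|\sum_{j\notin J}d_j|\le L(1+k^{1/3})$ and $k^{1/3}|\xi|\le k+|\xi|^{3/2}$.
These imply
$|\prod_{j\notin J}(1+\xi d_j)|\le C^{k+1}e^{C|\xi|^{3/2}}$, and so
$|e_l(d_{J^c})|\le C^{k+l+1}\,l!^{-2/3}$. The sum over $l$ in (\ref{hoeff})
therefore converges, with mean square at most $C^{k+1}k!$. Finally,
\[
\sum_{|J|=k}\prod_{j\in J}|d_j|^2
\le\Big(\sum_{|J|=k}\prod_{j\in J}|d_j|^{3/2}\Big)^{4/3}\le L^{2k}k!^{-4/3},
\]
whence $\EE|\mathcal Z_{\rm G}|^2\le\sum_kC^{k+1}k!^{-1/3}<\infty$.

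To pass to Haar measure, use the polar decomposition
$(\chi_1,\dots,\chi_n)=\sqrt n\,\Sigma O$, in which $\Sigma>0$ is independent of
$O$ and has a conjugation-invariant law. The parts of $\mathcal Z$ and
$\mathcal Z_{\rm G}$ of degree $k$ in $T$ satisfy
\[
\mathcal Z^{(k)}=\tr\big[\wedge^kT\cdot\wedge^k(nOdO^\dagger)\big],\qquad
\EE(\mathcal Z^{(k)}_{\rm G}\,|\,O)
=\tr\big[\mathcal L(\wedge^kT)\cdot\wedge^k(nOdO^\dagger)\big],
\]
where $\mathcal L(M)=\EE(\wedge^k\Sigma)M(\wedge^k\Sigma)$ acts on
${\rm End}(\wedge^k\mathbb C^n)$. This space is a multiplicity-free
representation of ${\rm U}(n)$ and of ${\rm O}(n)$~\cite{howe}. As $\mathcal L$
commutes with the group, it is a scalar on each irreducible component.

These scalars are at least $e^{-Ck}$, with $C$ absolute. Indeed,
$\EE\log\Sigma=\theta\cdot1$, and Gram--Schmidt orthogonalization gives
$2n\theta=\sum_{j=1}^n\EE\log(\xi_j/\beta n)\ge-Cn$, where $\xi_j$ is chi-squared
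with $\beta j$ degrees of freedom. The map
$M\mapsto(\wedge^k\Sigma)M(\wedge^k\Sigma)$ is the exponential of a self-adjoint
operator with mean $2k\theta$, so Jensen's inequality gives
$\mathcal L\ge e^{2k\theta}$. By Schur orthogonality, different components
contribute orthogonal functions of $O$. Hence
$\EE|\mathcal Z^{(k)}|^2\le e^{2Ck}\EE|\mathcal Z_{\rm G}^{(k)}|^2$. The Gaussian
bound for $\xi T$ on the circle $|\xi|=2e^C$ shows that the right side is at most
$C_L4^{-k}$. Summing the $L^2$ norms over $k$ proves (\ref{lip}).

The fifth step assembles these estimates. Let $x_j=N\rho(\lambda_j-E)$ for the
$n$ levels in $I$, and put
\[
d_j(w)=\frac1{x_j-w}-\frac{\ii\pi}\kappa,\qquad F=\frac{f_z(X)}\rho,\qquad
Z_a(w)=\frac{\det(X'+V_a-z)}{\det(X'-z)\det(1+mV_a)} .
\]
Because $f_z$ is constant on $I$, we have the exact decomposition
\begin{equation}\label{split}
\rho^{-1}\big[(X'-z)^{-1}-m\big]=F+NUO\,d(w)\,O^\dagger U^\dagger ,
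\end{equation}
in which $F$ does not depend on $O$. It follows that
\begin{equation}\label{factor}
Z_a(w)=\det(1+A_aF)\;\mathcal Z\big(T_a(w),d(w)\big),\qquad
T_a(w)=\frac Nn\,U^\dagger(1+A_aF)^{-1}A_aU .
\end{equation}
The first factor tends to $1$ by (\ref{born}). Let $T_a^0=(N/n)U^\dagger A_aU$.
Since $(N/n)P=(\kappa/n)\pi_I(X)$, Eq.~(\ref{mean}) shows that the traces of all
words in the $T_a^0$ and their adjoints converge in probability to the
corresponding limits in $\tau$. Also, by (\ref{born}),
\[
(1+AF)^{-1}A-A=-AFA+(AFAF_1)(1+Y)^{-1}(F_2A).
\]
Multiply on both sides by $\pi_I(X)^{1/2}$. The first term then has negligible
trace and Hilbert--Schmidt norm, by (\ref{mean}) and (\ref{small}). The second
has negligible trace norm, by (\ref{small}) and (\ref{crude}). Thus
$\sup_w\|T_a(w)-T_a^0\|_\circ$ is negligible.

We now truncate $d(w)$. The normalized trace of (\ref{split}) reads
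$s_0(w)-m/\rho=\sum_jd_j(w)+N^{-1}\tr F$, and the last term is negligible. With
$d^y$ as in (\ref{dy}),
\[
d_j(w)-d_j^y(w)=d_j(\ii y)
+\mathbf 1_{|x_j|>y^2}\Big(\frac1{x_j-w}-\frac1{x_j-\ii y}\Big).
\]
By (\ref{micro}), $\sum_jd_j(\ii y)$ is $O(1/y)+o(1)$ in probability. The
counting bound following (\ref{micro}) gives
$\EE\sum_j|x_j-\ii y|^{-3/2}\le Cy^{-1/2}$, and bounds by $C/y$ the mean of
$\sum_j\sup_w|\cdot|$ of the second term. The constant $\ii\pi/\kappa$
contributes $O(n^{2/3}/\kappa)$ to the $\ell^{3/2}$ norm. Consequently
\begin{equation}\label{trunc}
|d(\ii y)|_*\to0,\qquad\sup_w|d(w)-d^y(w)|_*\to0
\end{equation}
in probability, as $N\to\infty$ and then $y\to\infty$. In particular
$\sup_w|d(w)|_*$ is tight.

Apply (\ref{lip}) conditionally on $X$. In the same iterated limit,
$Z_a(w)-\mathcal Z(T_a^0,d^y(w))\to0$ in probability. The convergence is locally
uniform in $w$, since a mean-square bound on an analytic function controls its
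supremum on smaller sets. Now
$\mathcal Z(T_a^0,d^y)=\det[\delta_{jk}+n(O^\dagger T_a^0O)_{jk}d_k^y]$ involves
only the finitely many levels with $|x_j|\le y^2$. For fixed $y$ these converge
in law by (iv).

A fixed number of columns of $\sqrt n\,O$ arise from Gaussian vectors $\chi_j$ by
a Gram--Schmidt matrix tending to the identity. We may thus replace
$n(O^\dagger T_a^0O)_{jk}$ by $\chi_j^\dagger T_a^0\chi_k$. A real linear
functional of these variables is a Gaussian quadratic form with matrix
$M=\sum_a(b^a\otimes T_a^0+{\rm h.c.})$. For $\beta=1$ the $T_a^0$ are symmetric,
so the $b^a$ may be taken symmetric and $M$ is real. Given $X$, the $r$th
cumulant of this form is $(2/\beta)^{r-1}(r-1)!\,\tr M^r$, with
$|\tr M^r|\le C^r$, and its limit is determined by $\tau$. The array therefore
converges to a limit independent of the levels. The same computation with $A_a$
in place of $T^0_a$ shows that this limit is $\Theta^a_{jk}$, an array of the
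kind studied in Ref.~\cite{ov}.

We have shown that the laws of the analytic functions
$(s_0-m/\rho,Z_1,\dots,Z_p)$ are approximated arbitrarily well by convergent
sequences. They therefore converge, and their limit is the limit as $y\to\infty$
of the sum and the determinants in (\ref{limit}). By (\ref{lip}), (\ref{trunc})
and $\mathcal Z(T,0)=1$, the limit of $Z_a(\ii y)$ tends to $1$ in probability as
$y\to\infty$. So the limit of $Z_a$ is almost surely not identically zero, and by
Hurwitz's theorem it has no zeros in the upper half-plane. Hence
$s_a=s_0-\partial_w\log Z_a$ converges, jointly in $a$. Up to the real constant
$\re m/\rho$, which does not affect the measure, its limit is (\ref{limit}). This
proves (A).

It remains to prove (B). By (A) we may compute in any model with the right
$\tau$. Suppose first that $S_1$ has fixed eigenvalues $e^{-2\ii\varphi_k}$,
$k\le r$, with $0<|\varphi_k|<\pi/2$, and that its other eigenvalues equal $1$.
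Take $H$ in the GUE, $E=0$, and $V=N^{-1}\sum_kv_k\chi_k\chi_k^\dagger$ with
$v_k=\tan\varphi_k$ and independent complex Gaussian $\chi_k$. The nonzero
eigenvalues of $V$ converge almost surely to the $v_k$, so (A) applies
conditionally on $V$.

For this model the joint density found in Refs.~\cite{am,sms} is exact. In
unfolded units, one rank-one step moves the ordered levels $x$ to $x'$ according
to
\[
\frac{v_k}\pi|\chi_{ki}|^2=\frac{\prod_j(x'_j-x_i)}{\prod_{j\ne i}(x_j-x_i)} ,
\]
where $\chi_{ki}$ are the components in the current eigenbasis. These weights sum
to $\sum_i(x'_i-x_i)$, and the Jacobian is the ratio of Vandermonde determinants
$\Delta(x')/\Delta(x)$. The transition density is thus
$\det[\gamma_k(x'_j-x_i)]\,\Delta(x')/\Delta(x)$, where $\gamma_k$ is the density
of $v_k/\pi$ times a standard exponential variable; the determinant enforces
interlacing. By Andr\'eief's identity, $r$ steps give the same expression with
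$\gamma=\gamma_1*\dots*\gamma_r$.

Let $p_j$ be the orthonormal polynomials for the weight
$\omega(x)=e^{-\pi^2x^2/2N}$, and let $D=\prod_k(1-v_k\partial_x/\pi)$. Then
$\int\gamma(x'-x)(Dp_j)(x')\,dx'=p_j(x)$. With
$K_N(x,x')=\sum_{j<N}p_j(x)p_j(x')\omega(x')$, the Eynard--Mehta
theorem~\cite{em} gives determinantal correlations with the block kernel
\[
\begin{pmatrix}K_N&K_N\gamma-\gamma\\ DK_N&DK_N\gamma\end{pmatrix},
\]
where $\gamma$ stands for the integral kernel $\gamma(x'-x)$ and $D$ acts on the
first variable. By the classical asymptotics of Hermite
polynomials~\cite{mehta,szego}, $K_N(x,x')\to K(x-x')$ locally uniformly for
complex $x$, and $\sup_{x'\in\mathbb R}K_N(x',x')=O(1)$. The Cauchy--Schwarz
inequality then bounds $K_N(x,x')$ uniformly for $x$ in a compact set and $x'$
real. Dominated convergence applies to every block. On
$e^{\ii\pi u(x-x')}$, the operator $D$ multiplies by $\prod_k(1-\ii v_ku)$ and
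$\gamma$ divides by the same factor. This product equals
$\mathcal D(u)\prod_k(1+\ii v_k)$, and (\ref{det}) follows.

For general $\tau$, let $\tau_N$ be the traces formed from the eigenvalues
$e^{-2\ii\varphi_k}$ of $S_1$ at size $N$, with any eigenvalue $-1$ slightly
displaced so that still $\tau_N\to\tau$. The limit law for $\tau_N$ is given by
the case just treated. These laws converge to the law for $\tau$. To see this,
realize $\tau_N$ by a deterministic perturbation of a GUE matrix so large that
its statistics are within $1/N$ of their limit, and apply (A) along the resulting
sequence. The correlation functions converge too, since each marginal is the sine
process.

The corresponding functions are $\mathcal D_N(u)=\det[1-\ii\pi(1+u)A_1]$. They
converge locally uniformly, because their Taylor coefficients at $u=-1$ are
polynomials in the traces and $|\det(1+\xi A_1)|\le e^{C(|\xi|+|\xi|^2)}$. For
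real $|u|\ge1$,
\[
|\mathcal D_N(u)|^2=\prod_k\big[1+(u^2-1)\sin^2\varphi_k\big]
\ge1+(u^2-1)\sum_k\sin^2\varphi_k ,
\]
and the last sum tends to $\sigma^2>0$. Hence $K_+$ converges uniformly and $K_-$
converges in $L^2$. In each term of the determinant (\ref{det}), the factors
$K_-$ depend on disjoint pairs of variables. The determinant therefore converges
in $L^1_{\rm loc}$, which proves (B).

In summary, the joint local spectra of a Wigner matrix under finitely many
deterministic perturbations have a universal limit, fixed by the symmetry class
and the scattering matrices (\ref{SA}). The limit is given by (\ref{limit}) in
both classes, and by the determinant (\ref{det}) for a pair in the unitary class.
We have not found a closed formula for the higher correlation functions in the
orthogonal class, and the symplectic class, the spectral edge and the spatial
correlations of diffusive conductors are not treated here.

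\begin{thebibliography}{99}

\bibitem{mehta} M. L. Mehta, \emph{Random Matrices}, 3rd ed. (Elsevier,
Amsterdam, 2004).

\bibitem{fixed} P. Bourgade, L. Erd\H os, H.-T. Yau, and J. Yin, Commun. Pure
Appl. Math. {\bf 69}, 1815 (2016); L. Erd\H os, T. Kr\"uger, and D. Schr\"oder,
Forum Math. Sigma {\bf 7}, e8 (2019).

\bibitem{bh} P. Bourgade and J. Huang, arXiv:2607.07617.

\bibitem{sa} B. D. Simons and B. L. Altshuler, Phys. Rev. Lett. {\bf 70}, 4063
(1993).

\bibitem{am} I. L. Aleiner and K. A. Matveev, Phys. Rev. Lett. {\bf 80}, 814
(1998).

\bibitem{sms} I. E. Smolyarenko, F. M. Marchetti, and B. D. Simons,
arXiv:cond-mat/0201543.

\bibitem{ss} I. E. Smolyarenko and B. D. Simons, arXiv:cond-mat/0303475.

\bibitem{mss} F. M. Marchetti, I. E. Smolyarenko, and B. D. Simons,
arXiv:cond-mat/0304691.

\bibitem{huang} J. Huang, arXiv:1907.10214.

\bibitem{bead} C. Boutillier, Ann. Probab. {\bf 37}, 107 (2009); J. Najnudel and
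B. Vir\'ag, Probab. Theory Relat. Fields {\bf 179}, 589 (2021). The latter
describes each new spectrum by a random Herglotz function built on the sine
process, as does Eq.~(\ref{limit}).

\bibitem{himwich} Z. Himwich, arXiv:2604.27619.

\bibitem{minor} Z. Bao, G. Cipolloni, L. Erd\H os, J. Henheik, and O. Kolupaiev,
arXiv:2503.06549.

\bibitem{quenched} G. Cipolloni, L. Erd\H os, and D. Schr\"oder,
arXiv:2106.10200.

\bibitem{by} P. Bourgade and H.-T. Yau, Commun. Math. Phys. {\bf 350}, 231
(2017).

\bibitem{ces} G. Cipolloni, L. Erd\H os, and D. Schr\"oder, \emph{Rank-uniform
local law for Wigner matrices}, arXiv:2203.01861.

\bibitem{overlaps} L. Benigni and G. Cipolloni, \emph{Fluctuations of eigenvector
overlaps and the Berry conjecture for Wigner matrices}, Electron. J. Probab.
{\bf 29} (2024); L. Benigni and P. Lopatto, arXiv:2606.06419.

\bibitem{rigid} L. Erd\H os, H.-T. Yau, and J. Yin, Adv. Math. {\bf 229}, 1435
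(2012); L. Erd\H os, A. Knowles, H.-T. Yau, and J. Yin, Electron. J. Probab.
{\bf 18}, no.~59 (2013).

\bibitem{ceh} G. Cipolloni, L. Erd\H os, and J. Henheik, \emph{Eigenstate
thermalisation at the edge for Wigner matrices}, arXiv:2309.05488, Theorem 2.2.

\bibitem{bmp} P. Bourgade, K. Mody, and M. Pain, Commun. Math. Phys. {\bf 390},
1017 (2022).

\bibitem{related} The idea that a small Gaussian component mixes neighboring
eigenvectors underlies the eigenvector moment flow of Ref.~\cite{by}. For single
spectra, a coupling within a spectral window is used in \emph{Delocalization and
bulk universality for finite-volume Anderson models at weak disorder},
arXiv:2612.36895, and an asymptotic rotation symmetry in \emph{Bulk universality
for Erd\H os--R\'enyi graphs with diverging mean degree}, arXiv:2612.28928.

\bibitem{mssp} A. W. Marcus, D. A. Spielman, and N. Srivastava, Ann. Math.
{\bf 182}, 327 (2015).

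\bibitem{howe} For ${\rm U}(n)$ this is Pieri's rule. For ${\rm O}(n)$ it follows
from skew duality, R. Howe, Trans. Amer. Math. Soc. {\bf 313}, 539 (1989): the
commutant of ${\rm O}(n)$ on $\wedge(\mathbb C^n\otimes\mathbb C^2)$ is generated
by $\mathfrak{so}_4=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, so the multiplicity
spaces are irreducible $\mathfrak{so}_4$-modules. The subspace
$\wedge^k\otimes\wedge^k\cong{\rm End}(\wedge^k\mathbb C^n)$ is a weight space,
and every weight of an irreducible
$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$-module is simple.

\bibitem{ov} G. Olshanski and A. Vershik, Amer. Math. Soc. Transl. Ser. 2
{\bf 175}, 137 (1996).

\bibitem{em} B. Eynard and M. L. Mehta, J. Phys. A {\bf 31}, 4449 (1998);
A. Borodin and E. M. Rains, J. Stat. Phys. {\bf 121}, 291 (2005). We use the
following form. A density proportional to
$\det[\phi_j(x_i)]\det[\gamma(x_i,x'_j)]\det[\tilde\phi_j(x'_i)]$, with
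$\iint\phi_j\gamma\tilde\phi_k=\delta_{jk}$, is determinantal. Its blocks are
$\sum_j\tilde\phi^a_j(x)\phi^b_j(x')-\mathbf 1_{a<b}\,\gamma(x,x')$ for
$a,b\in\{0,1\}$, where $\phi^0=\phi$, $\phi^1=\phi\gamma$,
$\tilde\phi^0=\gamma\tilde\phi$ and $\tilde\phi^1=\tilde\phi$.

\bibitem{szego} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed. (American
Mathematical Society, Providence, 1975), Chap.~VIII.

\end{thebibliography}
\end{document}
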